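# Exotic actions of rank-one groups on infinite-dimensional symmetric spaces of arbitrary finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monod constructed exotic representations of PU(1,n), n ≤ ∞, into PU(1,∞), and classified those of PU(1,∞) under an extra hypothesis. Ruiz Stolowicz and Wang–Yang recently completed the classification for this target. We solve the problem for every target PU(p,∞) with 1 ≤ p < ∞. The source may be any connected semisimple Lie group without compact factors, or one of PO(1,∞), PU(1,∞), PSp(1,∞). As a consequence, every continuous irreducible representation PO(1,n)° → O(p,∞) comes from the spherical principal series. This answers a question of Py and Sánchez.

## 1. Introduction

A *Pontryagin space of index p* is a separable Hilbert space $\Pi=\Pi_+\oplus\Pi_-$, with $\dim\Pi_+=p<\infty$, carrying the form
$$[x,y]=\langle x_+,y_+\rangle-\langle x_-,y_-\rangle .$$
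Spaces are complex unless stated otherwise, and forms are linear in the first variable. The group U(Π) of the form carries the strong operator topology. It is written U(p,∞) when $\dim\Pi=\infty$.

The quotient PU(p,∞) acts on the rank p symmetric space of positive p-planes. For p = 1 it is the holomorphic isometry group of $\mathbf H^\infty_{\mathbb C}$, with the topology of pointwise convergence. *Irreducible* means that Π has no closed invariant subspace other than 0 and Π. We write ℕ = {0,1,2,…}.

### Previous results

**Targets of rank one.** Monod [Mo, Theorems 1.13 and 1.15] constructed irreducible representations PU(1,n) → PU(1,∞) that multiply translation lengths by t ∈ (0,1). He also constructed such self-representations $\Sigma_t$ of $\mathrm{Is}(\mathbf H^\infty_{\mathbb C})$, for 0 < t ≤ 1. He proved that the $\Sigma_t$ are the only irreducible self-representations satisfying a condition on canonical orbits [Mo, Theorem 1.17].

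Wang and Yang [WY] removed that condition. They also classified the continuous irreducible representations PU(1,n) → PU(1,∞) for n ≥ 2. The case n = 1 is due to Ruiz Stolowicz [RS]; an independent solution by Liang, Long and Viola is reported in [WY]. The real analogues are due to Monod and Py [MP1, MP2].

**Targets of higher rank.** Duchesne [D] proved that simple sources of rank at least two have no exotic representations. The Lorentz group SO(1,3) was treated by Naimark and Ismagilov [N3, I]. For other sources of rank one I know only of partial results.

The spherical principal series gives irreducible representations PO(1,n)° → O(p,∞) with $p=\binom{n+m-1}{m}$, m ∈ ℕ [MP1]. There are no irreducible representations when 2 < p < n and n > 4 [MP1], or when p = 2 and n ≥ 3 [PS]. Py and Sánchez [PS, §1.2] ask whether the spherical principal series gives all of them, or at least all possible values of p.

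### New results

On the unit sphere of $\mathbb R^n$, respectively $\mathbb C^n$, consider the kernels
$$K_t(z,w)=(1-\langle z,w\rangle)^t,\qquad K_{a,b}(z,w)=(1-\langle z,w\rangle)^a\,(1-\langle w,z\rangle)^b .$$
Here t > 0, and a, b are real with a + b > 0. Powers are principal, and the kernels are 0 on the diagonal. In §3 we attach a representation $\pi_\theta$ to each parameter θ in the following table, where m runs over ℕ.

| Group | Parameter θ | Index p |
|---|---|---|
| PO(1,n)°, n ≥ 3 | $t$, with $m<t<m+1$ | $\binom{n+m-1}{m}$ |
| PU(1,n), n ≥ 2 | $(t,0)$ or $(0,t)$, with $m<t<m+1$ | $\sum_{0\le i\le m/2}\binom{n+m-2i-1}{n-1}$ |
| PU(1,1) | $(a,b)\in[m,m+1]^2\setminus\mathbb Z^2$ | $m+1$ |

**Theorem A.** *Let G be a connected semisimple Lie group without compact factors, and let 1 ≤ p < ∞. Every continuous irreducible homomorphism G → PU(p,∞) factors through a quotient of G that appears in the table. For the groups in the table, the conjugacy classes of such homomorphisms correspond bijectively, via $\theta\mapsto\pi_\theta$, to the parameters of index p.*

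**Theorem B.** *Let 1 ≤ p < ∞, and let ρ : 𝒢 → PU(p,∞) be an irreducible homomorphism.*

1. *If 𝒢 = PU(1,∞), then ρ is continuous and p = 1. It is conjugate to exactly one of the representations $\Sigma_t|_{\mathcal G}$, $\overline{\Sigma}_t|_{\mathcal G}$ with 0 < t ≤ 1.*
2. *If 𝒢 = PO(1,∞), then ρ is continuous and p = 1. It is conjugate to the complexification of one of the self-representations of [MP2].*
3. *If 𝒢 = PSp(1,∞) and ρ is continuous, then p = 2, and ρ is conjugate to the map induced by Sp(1,∞) ⊂ U(2,∞).*

The classifications for PU(1,n), n ≤ ∞, in [RS, WY] are the case p = 1 of these theorems. The main new content is the classification for rank-one sources and all p ≥ 2. The proofs use none of the earlier classifications.

We deduce Theorem A from a statement that does not assume irreducibility. A subspace is *neutral* if the form vanishes on it. From now on, a *representation* is a continuous homomorphism to U(Π).

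**Theorem C.** *Let G be as in Theorem A and simply connected. Let π be a representation of G on a Pontryagin space, with no nonzero invariant neutral subspace. Then π is the orthogonal sum of a representation on a negative definite space, a finite-dimensional representation, and finitely many representations $\pi_\theta$ of simple factors of G.*

Real and quaternionic targets, and the question of Py and Sánchez, are treated in Corollary D in §5.

**Method.** A theorem of Naimark provides a highest weight vector in Π itself. Neutral subspaces are finite-dimensional, so the orbit of this vector under many subgroups spans a finite-dimensional space. This makes the highest weight dominant integral except in a few cases, which an eigenvalue computation settles.

Several ingredients are borrowed. The kernels are those of the classical intertwining operators, and their eigenvalues are essentially known (compare [JW]). The kernels $K_{a,b}$ are used for p = 1 in [WY]. The use of subalgebras 𝔰𝔲(1,2) follows Helgason's SU(2,1)-reduction [He, Ch. IX]. Automatic continuity is derived from Tsankov's theorem, as in [MP2].

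## 2. Preliminaries

The *number of positive squares* of a Hermitian kernel is the supremum of the numbers of positive eigenvalues of its finite principal submatrices. Its *rank* is defined similarly. We use the following standard facts, valid over ℝ and ℂ [IKL, Ch. I].

* **(P1)** A subspace on which the form is nonnegative has dimension at most p. Hence a family of vectors whose Gram kernel has finite rank spans a finite-dimensional space.
* **(P2)** A closed nondegenerate subspace W is a Pontryagin space, and $\Pi=W\oplus W^\perp$.
* **(P3)** The Gram kernel of a total family has exactly p positive squares. Two total families with the same Gram kernel correspond under a unique isomorphism of Pontryagin spaces. Every continuous Hermitian kernel on a compact metric space with finitely many positive squares is the Gram kernel of such a family.
* **(P4)** If $[x_k,x_k]\to[x,x]$, and $[x_k,y]\to[x,y]$ for all y in a total set, then $x_k\to x$.

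Eigenvectors of a group with characters χ and χ′ are orthogonal unless $\chi\overline{\chi'}=1$. Together with (P1), this gives:

* **(P5)** The eigenspace of a non-unitary character is neutral, hence finite-dimensional. At most 2p characters have an eigenvector v ≠ 0 with [v,v] ≥ 0.

**Naimark's theorem** [N2]. *A representation of a connected solvable Lie group on a Pontryagin space of index p ≥ 1 has a common eigenvector v ≠ 0 with [v,v] ≥ 0.*

We recall how this follows from the same statement for commuting families in U(Π), proved in [N1]. Take a connected normal subgroup of codimension one. By induction it has an eigenspace W containing a nonzero nonnegative vector. By (P5) and connectedness, W is invariant under the whole group. If W is degenerate, apply Lie's theorem to its radical. Otherwise W is a Pontryagin space of positive index on which the group acts by commuting operators.

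**Lifting.** Let $(e_i)$ be an orthonormal basis of $\Pi_+$. Then $\|x\|^2=2\sum_i|[x,e_i]|^2-[x,x]$. So for U ∈ U(Π), the norm $\|U\|=\|U^{-1}\|$ is bounded in terms of the $\|Ue_i\|$. It follows that U(Π) is a separable metrizable topological group.

The map U(Π) → PU(Π) has local continuous sections, obtained by making one matrix coefficient positive. Hence Bargmann's argument applies. A continuous homomorphism G → PU(Π) pulls back U(Π) to a central Lie group extension of G by the circle. If G is simply connected and semisimple, this extension splits by Whitehead's lemma. The splitting is unique because G is perfect. For such G, conjugacy classes of continuous homomorphisms to PU(Π) therefore correspond to isomorphism classes of representations on Π.

## 3. The representations $\pi_\theta$

We treat two cases together.

* In the *real case*, G is the universal cover of SO(1,n)°, n ≥ 3, and $S=S^{n-1}$. The parameter is θ = t.
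* In the *complex case*, G is the universal cover of SU(1,n), n ≥ 1, and $S=S^{2n-1}$. The parameter is θ = (a,b), and we put t = a + b and s = a − b.

### 3.1 Signatures

**Lemma 3.1.** *Let θ be real with t > 0. In the complex case with n = 1, assume |a − b| ≤ 1. Let c ≠ 0 be real. If t ∈ ℕ (real case) or (a,b) ∈ ℕ² (complex case), then $K_\theta$ has finite rank. Otherwise, $cK_\theta$ has finitely many positive squares if and only if θ is in the table and $(-1)^mc>0$. It then has infinite rank and exactly p positive squares, with p as in the table.*

*Proof.* The kernel is continuous. Its rank and its number of positive squares are therefore the numbers of nonzero and of positive eigenvalues of its integral operator on $L^2(S)$. Write $(x)_j=x(x+1)\cdots(x+j-1)$.

*Real case.* We use the Funk–Hecke and Rodrigues formulas and integrate by parts j times. The eigenvalue on the space $\mathcal H^j$ of harmonics of degree j is then a positive multiple of
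$$(-t)_j\int_{-1}^1(1-x)^{t-j}(1-x^2)^{j+(n-3)/2}\,dx. \tag{1}$$
If t ∈ ℕ, this vanishes for j > t. If m < t < m + 1, then $(-1)^m(-t)_j$ is positive for j = m, m − 2, …, and negative for all other j. Finally, $\sum_i\dim\mathcal H^{m-2i}=\binom{n+m-1}{m}$.

*Complex case: eigenvalues.* Let $\mathcal H^{j,k}$ be the space of harmonics of bidegree (j,k). For n = 1 only the pairs with jk = 0 occur. If $h\in\mathcal H^{j,k}$, z ∈ S, and W is a standard complex Gaussian vector, then
$$\mathbb E\big[e^{\sigma\langle z,W\rangle+\tau\langle W,z\rangle}h(W)\big]=e^{\sigma\tau}\sigma^j\tau^k\,h(z).$$
Also $\mathbb E|W|^{2d}=(n)_d$. So, for the probability measure on S, the kernel $\langle z,w\rangle^{j+q}\langle w,z\rangle^{k+q}$, q ∈ ℕ, acts on $\mathcal H^{j,k}$ by the scalar
$$\frac{(j+q)!\,(k+q)!}{q!\,(n)_{j+k+q}}.$$
All other monomials in ⟨z,w⟩ and ⟨w,z⟩ act by zero. For 0 < r < 1, the kernel $(1-r\langle z,w\rangle)^a(1-r\langle w,z\rangle)^b$ therefore acts by
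$$r^{j+k}\,\frac{(-a)_j(-b)_k}{(n)_{j+k}}\;{}_2F_1(j-a,\,k-b;\,n+j+k;\,r^2).$$
Let r → 1. By dominated convergence and Gauss's summation formula, the eigenvalue of $K_{a,b}$ on $\mathcal H^{j,k}$ is
$$\Gamma(n)\Gamma(n+t)\,x_j\,y_k,\qquad x_j=\frac{(-a)_j}{\Gamma(n+b+j)},\quad y_k=\frac{(-b)_k}{\Gamma(n+a+k)}. \tag{2}$$
The rank is finite if (a,b) ∈ ℕ². By symmetry we may now assume a ∉ ℕ. Then $x_j$ is nonzero and of constant sign for large j.

*Complex case, n ≥ 2.* Suppose $cK_{a,b}$ has finitely many positive squares. Then all nonzero $y_k$ have the same sign.

If b ∉ ℕ, then in the same way all nonzero $x_j$ have the same sign. The kernel is then semidefinite and vanishes on the diagonal, so it is zero. This is absurd.

If b ∈ ℕ and b ≥ 1, then $y_{b-1}$ and $y_b$ have opposite signs, because n + a + b − 1 > 0. Hence b = 0.

For b = 0, the nonzero eigenvalues have the signs of $(-t)_j$ and multiplicities $\binom{n+j-1}{n-1}$. This gives the second row of the table.

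*Complex case, n = 1.* Here a, b > −1/2, so the Gamma factors are positive. The eigenvalues have the signs of $(-a)_j$ for j ≥ 0 and of $(-b)_k$ for k ≥ 1. For a non-integer x > −1, the eventual sign of $(-x)_j$ is $(-1)^{\lfloor x\rfloor+1}$.

Put m = ⌊a⌋. Finiteness forces $(-1)^mc>0$. It also forces b ∈ ℤ or ⌊b⌋ ≡ m mod 2. Since |a − b| ≤ 1, both alternatives give b ∈ [m, m+1]. Since t > 0, we have m ≥ 0.

Conversely, let (a,b) be in the third row. Then $(-1)^mK_{a,b}$ is positive exactly on the Fourier modes −m, −m + 2, …, m. There are m + 1 of these. ∎

### 3.2 Eigenvectors of the parabolic subgroup

Define the action of G on S, and a cocycle j, by $g(1,z)=j(g,z)\,(1,gz)$. The action is transitive on ordered pairs of distinct points, and
$$1-\langle z,w\rangle=j(g,z)\,\overline{j(g,w)}\,(1-\langle gz,gw\rangle).\tag{3}$$
Let ℓ be the continuous logarithm of j with ℓ(1,z) = 0. It is an additive cocycle. For complex θ, put $J_\theta=e^{t\ell}$ in the real case and $J_\theta=e^{a\ell+b\bar\ell}$ in the complex case. By continuity in g we may take logarithms in (3). For real θ with t > 0 this gives
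$$K_\theta(z,w)=J_\theta(g,z)\,\overline{J_\theta(g,w)}\,K_\theta(gz,gw).\tag{4}$$

Let $z_\pm=(\pm1,0,\dots,0)$. Let $A=\{d_r\}$ be the one-parameter group that multiplies $(1,z_\pm)$ by $e^{\pm r}$ and fixes their orthogonal complement. The stabilizer of $z_+$ is P = MAN, and MA is the stabilizer of both points $z_\pm$.

In the complex case, $\ell(\cdot,z_+)$ is a homomorphism on P. Its kernel SU(n−1)N lies in the commutator subgroup. For n ≥ 2 the group P is connected and the image is ℂ. For n = 1 the image is ℝ + iπℤ, and M is the centre of G.

Thus every continuous character of P is of the form $J_\theta(\cdot,z_+)$ with θ ∈ ℂ². For n ≥ 2 the parameter is unique. For n = 1 it is unique modulo ℤ(1,−1), and we choose it with |Re s| ≤ 1. In the real case, the characters of P that are trivial on M are the $J_t(\cdot,z_+)$.

Let h ∈ MA and write $\ell(h,z_+)=r+i\varphi$. Then $\ell(h,z_-)=-r+i\varphi$ by (3). So
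$$J_\theta(h,z_\pm)=e^{\pm tr+is\varphi},\tag{5}$$
where the term $is\varphi$ is absent in the real case.

**Lemma 3.2.** *Let π be a representation of G. Let v be a P-eigenvector with character $J_\theta(\cdot,z_+)$, where Re t > 0. Define $u:S\to\Pi$ by $\pi(g)v=J_\theta(g,z_+)\,u(gz_+)$. Then*
$$\pi(g)u(z)=J_\theta(g,z)\,u(gz).\tag{6}$$
*Either the u(z) span a neutral space, or θ is real and $[u(z),u(w)]=cK_\theta(z,w)$ for some real c ≠ 0.*

*If π(G)v spans an infinite-dimensional space, then the second alternative holds, θ is in the table, and $(-1)^mc>0$.*

*Proof.* The cocycle identity shows that u is well defined and satisfies (6). It is continuous. If $[u(z_+),u(z_-)]=0$, then all products vanish, by double transitivity and continuity.

Otherwise $J_\theta(h,z_+)\overline{J_\theta(h,z_-)}=1$ for all h ∈ MA. By (5), θ is real. By (4) and (6), the ratio $[u(z),u(w)]/K_\theta(z,w)$ is G-invariant on pairs of distinct points, hence constant. The constant is real because both kernels are Hermitian. The identity extends to the diagonal by continuity.

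The last assertion follows from (P1) and Lemma 3.1. ∎

### 3.3 Construction

Let θ be in the table. By Lemma 3.1 and (P3), the kernel $(-1)^mK_\theta$ is the Gram kernel of a total family $(u(z))_{z\in S}$ in an infinite-dimensional Pontryagin space $\Pi_\theta$ of index p. By (4) and (P3), formula (6) defines a homomorphism $\pi_\theta:G\to U(\Pi_\theta)$.

By (P4), u is continuous. Hence $[\pi_\theta(g)x,u(z)]=[x,\pi_\theta(g^{-1})u(z)]$ is continuous in g, and (P4) shows that $\pi_\theta$ is strongly continuous. The centre of G acts by scalars. So $\pi_\theta$ induces a homomorphism from PO(1,n)° or PU(1,n) to PU(p,∞).

**Lemma 3.3.** *The $\pi_\theta$ are irreducible and pairwise non-isomorphic.*

*Proof.* Put $v_\pm=u(z_\pm)$. We claim that
$$\lim_{r\to\infty}e^{-tr}\pi_\theta(d_r)x=\frac{[x,v_-]}{[v_+,v_-]}\,v_+\qquad(x\in\Pi_\theta).\tag{7}$$
For $x=v_-$ this is clear. For x = u(z) with $z\ne z_-$, it follows from $d_rz\to z_+$ and from (4) with $w=z_-$. In the same way, for y = u(w),
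$$e^{-tr}\pi_\theta(d_{-r})y\longrightarrow\frac{[y,v_+]}{[v_-,v_+]}\,v_-.$$
So for arbitrary x, (7) holds after pairing with any u(w). The self-product of the left side is $e^{-2tr}[x,x]$, which tends to $0=[v_+,v_+]$. Now (P4) proves (7).

A nonzero closed invariant subspace contains some x with $[x,v_-]\neq0$. By (7) it contains $v_+$, so it is the whole space.

Formula (7) also shows that $\pi_\theta$ determines t and the line $\mathbb Cv_+$. It therefore determines the character of P on this line. This character determines θ, also for n = 1, because |s| < 1 throughout the third row. ∎

## 4. Highest weight vectors

In this section G is simply connected, semisimple and without compact factors, and π is any representation of G on a Pontryagin space. See [Kn, Chs. VI–VII] for the structure theory.

Fix an Iwasawa decomposition 𝔤 = 𝔨 ⊕ 𝔞 ⊕ 𝔫. Let P = MAN be the minimal parabolic subgroup, and let $\bar N$ be opposite to N. Choose a maximal abelian 𝔱 ⊂ 𝔪, and order the roots of $(\mathfrak t\oplus\mathfrak a)_{\mathbb C}$ compatibly with 𝔫. The resulting Borel subalgebra 𝔟 lies in $\mathrm{Lie}(P)_{\mathbb C}$. Each simple root restricts on 𝔞 either to zero or to a simple restricted root.

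For a subgroup H, call v *H-finite* if π(H)v spans a finite-dimensional space. For $\lambda\in\mathfrak a^*_{\mathbb C}$, let $E_\lambda$ be the space of N-fixed vectors on which exp X acts by $e^{\lambda(X)}$ for all X ∈ 𝔞. It is P-invariant.

**Lemma 4.1.** *Let $v\in E_\lambda$ and $f(g)=[\pi(g)v,v]$. Either f is constant, or Re λ > 0 on the open positive chamber.*

*Proof.* Let X be in that chamber and put d = exp rX. For $\bar n\in\bar N$ and h ∈ M,
$$f(\bar nh)=e^{2r\operatorname{Re}\lambda(X)}f(d\bar nd^{-1}h).$$
As r → ∞, we have $d\bar nd^{-1}\to1$. If Re λ(X) ≤ 0, it follows that $f(\bar nh)$ does not depend on $\bar n$.

So f is left $\bar N$-invariant on the dense set $\bar NMAN$, and hence everywhere. It is also left N-invariant. Since N and $\bar N$ generate G, it is constant. ∎

Suppose Re λ > 0 on the open positive chamber. Then $E_\lambda$ is neutral and finite-dimensional by (P5), so 𝔟 acts on it. A *highest vector* is a nonzero vector in such an $E_\lambda$ that is an eigenvector for 𝔟 and for the centre of G. By Lie's theorem, one exists whenever $E_\lambda\ne0$. We write Λ for its 𝔟-weight.

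**Lemma 4.2.** *Let v be a highest vector. Suppose that for each simple root α not vanishing on 𝔞 there is a connected Lie subgroup H such that v is H-finite and $\mathfrak{sl}_2(\alpha)\subset\mathrm{Lie}(H)_{\mathbb C}$. Then v is G-finite.*

*Proof.* For the remaining simple roots, the same hypothesis holds with H = M°.

For a smooth vector ξ, the function $\phi_\xi(g)=[\pi(g)v,\xi]=[v,\pi(g^{-1})\xi]$ is smooth. Let $\mathcal U=U(\mathfrak g_{\mathbb C})$ act on functions by left-invariant differential operators. Let I be the left ideal annihilating all the $\phi_\xi$.

If v is H-finite and $D\in U(\mathrm{Lie}(H)_{\mathbb C})$, then $D\phi_\xi(g)=[\pi(g)Dv,\xi]$. So I contains X − Λ(X) for all X ∈ 𝔟. It also contains a power of each negative simple root vector. A highest weight module whose generator is killed by such powers is finite-dimensional [Hu, §21]. Hence 𝒰/I is spanned by finitely many elements $D_1=1,D_2,\dots,D_k$.

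Along each curve g exp(rX), the vector $(D_i\phi_\xi)_i$ satisfies a linear differential equation that does not depend on ξ. Since G is connected, $\phi_\xi$ is determined by the k numbers $D_i\phi_\xi(1)$.

Thus the pairing between the span of π(G)v and the smooth vectors has finite rank. Smooth vectors are dense, so that span is finite-dimensional. ∎

**Proposition 4.3.** *Let v be a highest vector that is not G-finite. Then $G=G_1\times G_2$, where $G_2$ fixes v and $G_1$ is one of the groups of §3. The vector v is an eigenvector of the parabolic subgroup of $G_1$, with character $J_\theta(\cdot,z_+)$ and Re t > 0.*

*Proof.* **Step 1: reduction to rank one.** For a simple restricted root γ, let $L_\gamma$ be the identity component of the centralizer of ker γ ⊂ 𝔞. If Re λ is not proportional to γ, then $\pi(L_\gamma)v$ lies in an eigenspace of exp(ker γ) with non-unitary character. By (P5), v is then $L_\gamma$-finite.

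By Lemma 4.2, this cannot happen for every γ. So Re λ = cγ for some simple restricted root γ and some c > 0.

Let β ≠ γ be another simple restricted root. Then v is $L_\beta$-finite and is killed by $\mathfrak g_\beta$. By $\mathfrak{sl}_2$-theory, ⟨Re λ, β⟩ ≥ 0. But ⟨γ,β⟩ ≤ 0. Hence γ is orthogonal to all other simple restricted roots. It therefore belongs to a simple factor $G_1$ of real rank one. Write $G=G_1\times G_2$.

The group $G_2$ commutes with $A\cap G_1$, so v is $G_2$-finite by (P5). Put $\mathfrak a_2=\mathfrak a\cap\mathfrak g_2$. In the $G_2$-module generated by v, the weights of $\mathfrak a_2$ are real. On the positive chamber they are at most $\operatorname{Re}\lambda|_{\mathfrak a_2}=0$, and their sum is zero. So $\mathfrak a_2$ acts trivially. As $G_2$ has no compact factors, it fixes v.

From now on $G=G_1$. If 𝔤 = 𝔰𝔲(1,1), then M is the centre and we are done.

**Step 2: 𝔤 = 𝔰𝔬(1,n), n ≥ 3.** Here M = Spin(n−1). Use the standard coordinates $\varepsilon_0$ on 𝔞 and $\varepsilon_1,\dots,\varepsilon_k$ on 𝔱. The simple roots not vanishing on 𝔞 are $\varepsilon_0-\varepsilon_1$ and, if n = 3, also $\varepsilon_0+\varepsilon_1$. They are roots of the subgroup H = Spin(1,3) that contains A and the circle T corresponding to $\varepsilon_1$.

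Let χ be the character of T on v. A Weyl element w ∈ H inverts T by conjugation. So for h ∈ T,
$$[\pi(w)v,v]=[\pi(w)\pi(h^{-1})v,\pi(h)v]=\chi(h)^{-2}\,[\pi(w)v,v].$$
Suppose χ ≠ 1. Then χ² ≠ 1, so [π(w)v, v] = 0. The vector v is an eigenvector of $P_H=TA(N\cap H)$, and $P_HwP_H$ is dense in H. Hence π(H)v spans a neutral space. By (P1) and Lemma 4.2, v is G-finite, which is a contradiction.

So $\Lambda_1=0$. Dominance for 𝔪 gives $\Lambda_1=\dots=\Lambda_k=0$. Therefore M fixes v, as required.

**Step 3: subalgebras 𝔰𝔲(1,2).** A bar denotes conjugation of roots with respect to 𝔤. Suppose that α and $\bar\alpha$ are positive roots forming a basis of a closed subsystem of type $A_2$. The corresponding $\mathfrak{sl}_3(\mathbb C)$ is stable under conjugation, which exchanges its two simple roots. Its real form is therefore 𝔰𝔲(1,2). This real form contains 𝔞, and its intersection with 𝔟 is a minimal parabolic subalgebra. Let $H_\alpha$ be the corresponding connected subgroup.

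Pull π back to the universal cover of SU(1,2). Then v is an eigenvector of its connected parabolic subgroup, with some parameter (a,b). In a basis that begins with $(1,z_+)$ and ends with $(1,z_-)$, the Cartan subalgebra consists of the matrices $\mathrm{diag}(\ell,\bar\ell-\ell,-\bar\ell)$. So a and b are the numbers $\Lambda(\alpha^\vee)$ and $\Lambda(\bar\alpha^\vee)$, and Re(a + b) > 0. Lemma 3.2 shows that one of the following holds.

* **(i)** v is $H_\alpha$-finite, and hence both numbers lie in ℕ.
* **(ii)** One of the two numbers is 0, and the other is a positive non-integer.

**Step 4: 𝔤 = 𝔰𝔲(1,n), n ≥ 2.** The positive roots are $\varepsilon_i-\varepsilon_j$ for 0 ≤ i < j ≤ n. For 0 < i < n, Step 3 applies to $\alpha_i=\varepsilon_0-\varepsilon_i$, whose conjugate is $\varepsilon_i-\varepsilon_n$. The two numbers are $\Lambda_0-\Lambda_i$ and $\Lambda_i-\Lambda_n$. Their sum t does not depend on i.

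If t were an integer, (i) would hold for every i. The simple roots not vanishing on 𝔞 are $\alpha_1$ and $\bar\alpha_{n-1}$, so v would be G-finite by Lemma 4.2.

Hence t is not an integer, and (ii) holds for every i. The numbers $\Lambda_0-\Lambda_i$, 0 < i < n, lie in {0,t}. They differ by integers, because v is M-finite. So they are all equal, and SU(n−1) fixes v. Thus v is a P-eigenvector, as required.

**Step 5: the remaining algebras do not occur.** In each case exactly one simple root α does not vanish on 𝔞.

* For 𝔰𝔭(1,n), n ≥ 2, of type $C_{n+1}$, conjugation exchanges $\varepsilon_1,\varepsilon_2$ and negates the other coordinates. Here $\alpha=\varepsilon_2-\varepsilon_3$ and $\bar\alpha=\varepsilon_1+\varepsilon_3$.
* For $\mathfrak f_{4(-20)}$, conjugation fixes $\varepsilon_1$ and negates the other coordinates. Here $\alpha=\frac12(\varepsilon_1-\varepsilon_2-\varepsilon_3-\varepsilon_4)$ and $\bar\alpha=\frac12(\varepsilon_1+\varepsilon_2+\varepsilon_3+\varepsilon_4)$.

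Step 3 applies in both cases. The linear groups Sp(1,n) and $F_{4(-20)}$ are simply connected, since their maximal compact subgroups are Sp(1) × Sp(n) and Spin(9). So G lies in a complex group, and the element $2\pi i(\alpha^\vee-\bar\alpha^\vee)$ of 𝔱 exponentiates to 1.

Hence $\Lambda(\alpha^\vee)-\Lambda(\bar\alpha^\vee)\in\mathbb Z$, which excludes (ii). By (i) and Lemma 4.2, v is G-finite, which is a contradiction. ∎

## 5. Finite-dimensional sources

**Proof of Theorem C.** The radical of a closed invariant subspace is invariant and neutral. So every closed invariant subspace is nondegenerate. We use induction on p; the case p = 0 is trivial.

Let p ≥ 1. Naimark's theorem gives an eigenvector v ≠ 0 of AN with [v,v] ≥ 0. Since N is the commutator subgroup of AN, v lies in some $E_\lambda$. If [π(g)v, v] is constant, then v is G-finite by (P1). Otherwise Lemma 4.1 applies, and we replace v by a highest vector in $E_\lambda$.

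Let W be the closed span of π(G)v. It is nondegenerate and contains a nonzero nonnegative vector, so its index is at least 1. If W is infinite-dimensional, then Proposition 4.3, Lemma 3.2 and (P3) show that it is isomorphic to some $\Pi_\theta$. By (P2), we can apply the induction hypothesis to $W^\perp$. ∎

**Proof of Theorem A.** Lift to the universal cover as in §2. An irreducible representation has no nonzero invariant neutral subspace. By Theorem C, the lift is some $\pi_\theta$. Existence, irreducibility and uniqueness of θ were proved in §3.3. ∎

Call θ *symmetric* if $K_\theta$ is real-valued. This happens in the real case, and for a = b in the third row. For such θ, let $\Pi_\theta^{\mathbb R}$ be the closed real span of the u(z). Its complexification is $\Pi_\theta$.

**Corollary D.** *Let G be as in Theorem C. Consider irreducible representations on infinite-dimensional Pontryagin spaces of positive index.*

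1. *Over ℝ they are exactly the spaces $\Pi_\theta^{\mathbb R}$ for symmetric θ, and the underlying real spaces of the other $\Pi_\theta$.*
2. *Over the quaternions, each is obtained from some $\Pi_\theta$ by extension of scalars.*
3. *For n ≥ 2 and p ≥ 1, every irreducible representation PO(1,n)° → O(p,∞) is a completed spherical principal series representation. In particular, $p=\binom{n+m-1}{m}$ for some m ∈ ℕ.*

*Proof.* We use two observations. First, by double transitivity, a continuous invariant ℝ-bilinear form on $\Pi_\theta$ is determined by its values on $\mathbb Cv_+\times\mathbb Cv_-$. The analogous statement holds on $\Pi_\theta^{\mathbb R}$. Second, if θ is not symmetric, then by (5) some element of M acts on both $v_\pm$ by the same unimodular scalar ζ with ζ² ≠ 1.

(1) Let W be one of the listed real spaces, with the form Re[·,·]. By (7), a nonzero closed invariant subspace contains a nonzero multiple of $v_+$. In the non-symmetric case it then contains $\mathbb Cv_+$, because ζ is not real. So W is irreducible.

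We claim that every continuous invariant symmetric bilinear form B on W is a multiple of Re[·,·]. For symmetric θ this is the first observation. Otherwise write
$$B(\xi v_+,\eta v_-)=\operatorname{Re}(c_1\xi\bar\eta+c_2\xi\eta).$$
Invariance under ζ gives $c_2=0$. So B = Re(c[·,·]) for some c ∈ ℂ, and symmetry of B makes c real.

Now let V be a real irreducible representation as in the statement. Its complexification has no nonzero finite-dimensional invariant subspace. By Theorem C it contains some $\Pi_\theta$. Taking real or imaginary parts gives a nonzero continuous intertwiner T : W → V, where W is the listed space for θ. The image of T is dense.

By the claim, T multiplies the form by a real constant c. Density gives c ≠ 0, and finiteness of the index of V gives c > 0. By (P3), $T/\sqrt c$ is an isomorphism.

(2) Let V be quaternionic. Its form has two complex components: a Hermitian form of finite index, and an alternating complex bilinear form ω. By Theorem C, the underlying complex space contains some $W\cong\Pi_\theta$.

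If θ is not symmetric, invariance under ζ gives $\omega|_W=0$. If θ is symmetric, then $\omega|_W$ is a multiple of the symmetric form $[x,\bar y]$, so again it is zero. Hence W is orthogonal to $W\mathbf j$ for the Hermitian component. By irreducibility, $V=W\oplus W\mathbf j$.

(3) For n ≥ 3, every θ is symmetric. For n = 2 we have PO(1,2)° = PU(1,1), and a generator of the centre of the universal cover acts by $e^{i\pi s}$. Since |s| < 1, the centre acts trivially only if a = b. So by (1) the representation is $\Pi_\theta^{\mathbb R}$, and its index is as stated.

In these cases $J_\theta(g,\cdot)=\mathrm{Jac}(g)^{-\tau}$, with τ = t/(n−1) for n ≥ 3 and τ = a for n = 2. The map $\phi\mapsto\int_S\phi(z)u(z)\,dz$ therefore intertwines the spherical principal series
$$\phi\longmapsto\mathrm{Jac}(g^{-1})^{1+\tau}\,\phi\circ g^{-1}$$
with $\pi_\theta$. It has dense image, and it is injective by the eigenvalue formulas of §3.1. So $\Pi_\theta^{\mathbb R}$ is the completion of this principal series with respect to its invariant form. ∎

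Part (3) answers both questions of [PS, §1.2] affirmatively.

## 6. Infinite-dimensional sources: proof of Theorem B

**Continuity in cases (1) and (2).** Tsankov [T] proved that every homomorphism from the unitary or orthogonal group of a separable infinite-dimensional Hilbert space to a separable topological group is continuous. So ρ is continuous on each point stabilizer in 𝒢.

Choose non-collinear points o, x, y in a real hyperbolic plane of the source space. Let $R_\varphi\in\mathcal G$ be the rotations of this plane about x. The function $\varphi\mapsto d(y,R_\varphi o)$ is strictly monotone near 0.

Let $g_k\to1$. For large k there are $\varphi_k\to0$ with $d(y,R_{\varphi_k}o)=d(y,g_ko)$. In the ball model centred at y, the points $R_{\varphi_k}o$ and $g_ko$ are vectors of equal length with the same nonzero limit. So there are $h_k\to1$ fixing y such that $h_kR_{\varphi_k}o=g_ko$.

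Then $g_k=h_kR_{\varphi_k}h_k'$, where $h_k'\to1$ fixes o. The three factors lie in the stabilizers of y, x and o. Hence $\rho(g_k)\to1$, and ρ is continuous.

**A common highest vector.** For n ≥ 4, let $G_n$ be the universal cover of SU(1,n), SO(1,n)° or Sp(1,n), in cases (1), (2), (3) respectively. The images of the $G_n$ form an increasing sequence with dense union in 𝒢. The lifts of ρ to the $G_n$ are unique, hence compatible; denote them all by π. By density, the group $\Gamma=\bigcup_n\pi(G_n)$ acts irreducibly.

Choose nested parabolic subgroups $M_nAN_n$ with the same $A=\{d_r\}$. By Naimark's theorem, each $AN_n$ has a nonzero nonnegative eigenvector. By (P5), a single character $d_r\mapsto e^{tr}$ occurs for infinitely many n, and hence for all n. The sets
$$\{v:\ \|v_+\|=1,\ \|v_-\|\le1,\ \pi(N_n)v=v,\ \pi(d_r)v=e^{tr}v\ \text{for all } r\}$$
are nonempty, nested and weakly compact. (Here $v_\pm$ denote the components of v in $\Pi_\pm$.) So they have a common element.

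The Γ-orbit of this element is total, so its Gram kernel is not constant. Lemma 4.1 gives Re t > 0.

Let E be the space of vectors that have this A-character and are fixed by every $N_n$. It is nonzero, has dimension at most p, and is invariant under every $M_n$.

The group $M_n$ has a normal subgroup SU(n−1), Spin(n−1) or Sp(n−1), respectively. For large n this subgroup has no nontrivial representation of dimension at most p. These subgroups are nested, so they all act trivially on E. The quotient is ℝ, trivial or Sp(1), independently of n. We can therefore choose v ∈ E that is a highest vector for every $G_n$.

**Case (1).** The vector v is an eigenvector of every $M_nAN_n$. The cocycles ℓ are compatible, so the parameter (a,b) and the vectors u(z) of Lemma 3.2 do not depend on n. Taken over all n, these vectors are total. So a and b are real, and the Gram kernel on every $S^{2n-1}$ is $cK_{a,b}$, with one constant c ≠ 0.

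By Lemma 3.1, a, b ≥ 0. Replacing ρ by its complex conjugate if necessary, we may assume a > 0. By formula (2), the eigenvalues of $cK_{a,b}$ on $\mathcal H^{1,0}$, $\mathcal H^{1,1}$ and $\mathcal H^{2,0}$ have the signs of
$$-ca,\qquad cab,\qquad ca(a-1).$$
Their multiplicities tend to infinity with n, whereas there are at most p positive squares. So none of these three numbers is positive. This gives c > 0, b = 0 and 0 < a = t ≤ 1.

The kernel $K_{t,0}$ then has exactly one positive square, so p = 1 by (P3). By (P3) and (6), the parameter determines π up to isomorphism. By density and continuity it determines ρ up to conjugacy.

Conversely, ρ determines the parameter. Indeed, $\rho(d_1)$ is a hyperbolic isometry of translation length t with attracting point ℂv, and (a,b) is read off from the character on this line.

It remains to identify these representations. Monod's $\Sigma_t$ stays irreducible on the index two subgroup PU(1,∞). This is because the restriction is non-elementary, and its unique irreducible part [Mo, §2] is invariant under the whole group. Since $\Sigma_t$ multiplies translation lengths by t, it and its complex conjugate realize the two parameters (t,0) and (0,t).

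**Case (2).** In the same way, the Gram kernel is $cK_t$ with t real and c ≠ 0. By formula (1), its eigenvalues on $\mathcal H^1$ and $\mathcal H^2$ have the signs of −ct and ct(t−1). So c > 0, 0 < t ≤ 1 and p = 1, and t determines ρ.

For each such t, [MP2] gives a continuous irreducible self-representation of PO(1,∞) that multiplies translation lengths by t. Its complexification is irreducible [Mo, Proposition 5.10], so it is conjugate to ρ.

**Case (3).** By Proposition 4.3, v generates a finite-dimensional irreducible $G_n$-module $V_n$. In the coordinates of Step 5, its highest weight is $\Lambda=l_1\varepsilon_1+l_2\varepsilon_2$, with integers $l_1\ge l_2\ge0$ and $l_1+l_2=t>0$.

Since $l_1>0$, the 2(n−1) weights $\Lambda-\varepsilon_1\pm\varepsilon_j$, 3 ≤ j ≤ n+1, occur in $V_n$. The element $d_r$ acts on their weight spaces by $e^{(t-1)r}$. If t ≠ 1, these spaces span a neutral subspace, which contradicts (P1) for large n.

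So $\Lambda=\varepsilon_1$, and $V_n$ is the standard module $\mathbb H^{1+n}=\mathbb C^{2+2n}$. Normalize these identifications to send v to a fixed highest weight vector; they are then compatible. By Schur's lemma, the form on $\bigcup V_n$ is a real multiple of the standard one. The multiple is nonzero because this union is dense, and it is positive because p is finite.

By (P3), Π is the standard space of index 2. By density and continuity, ρ is the standard representation. ∎
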